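\documentclass[11pt]{article}
\usepackage{amsfonts,amssymb,amsthm,amsmath,cite}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Ball}{\mathbb B}
\newcommand{\sn}{{\mathbb S}^{n-1}}
\newcommand{\Kn}{{\mathcal K}^n}
\newcommand{\Kp}{{\mathcal K}^n_+}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\oZ}{\operatorname{Z}}
\newcommand{\Zm}{\operatorname{Z}_{\min}}
\newcommand{\Um}{\operatorname{U}(m)}
\newcommand{\Gt}{\operatorname{G}_2}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\CV}{\operatorname{Conv}(\R^n)}
\newcommand{\proj}{\operatorname{proj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Pf}{\operatorname{Pf}}
\renewcommand{\d}{\,\mathrm{d}}

\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}

\title{Isoperimetric Inequalities for Unitary Valuations\\ on Convex Bodies and Functions}
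\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Among convex bodies of given volume in $\C^m$, balls are shown to be the only minimizers of the mean volume of the projections onto the subspaces in an arbitrary orbit of the unitary group. The same is proved for the groups $\Gt$ and $\Spin(7)$, and for all monotone unitarily invariant valuations of degree at most $m$. Sharp inequalities for the associated valuations on convex functions follow.
\bigskip
\end{abstract}

Let $\CV$ be the space of proper, lower semicontinuous, coercive convex functions on $\R^n$. For $n\ge3$, Colesanti, Ludwig and Mussnig \cite{CLM} determined the continuous, monotone, translation invariant Minkowski valuations on $\CV$ that intertwine the special linear group. They found the projection body and the difference body of the level set body of $f=\zeta\circ u$, where $u\in\CV$ and $\zeta$ is a decreasing weight. The support functions of these two bodies are the cases $k=n-1$ and $k=1$ of
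\begin{equation}\label{eq:projf}
V_k(\proj_E f)=\int_0^\infty V_k(\proj_E\{f\ge t\})\d t .
\end{equation}
Here $E$ is a $k$-dimensional subspace, $\proj_E$ is the orthogonal projection and $V_k$ is $k$-dimensional volume. Much of the interest in such valuations comes from the sharp inequalities that they satisfy, of which Zhang's affine Sobolev inequality \cite{Zhang} is the model. It is therefore natural to ask which of the monotone valuations provided by classification theorems satisfy an isoperimetric inequality.

For averages over \emph{all} subspaces $E$, the answer is classical. Write $\Kn$ for the set of convex bodies (non-empty compact convex sets) in $\R^n$, let $\Ball$ be the unit ball and $\kappa_n$ its volume, and set $r(K)=(V_n(K)/\kappa_n)^{1/n}$. The intrinsic volumes satisfy
\begin{equation}\label{eq:classical}
V_k(K)\ge V_k(\Ball)\, r(K)^k
\end{equation}
for $1\le k\le n-1$, and among bodies with interior points only balls give equality (see \cite[Chapter 7]{Schneider} or \cite[Theorem 1.1]{MY}). Functional versions are due to Bobkov, Colesanti and Fragal\`a \cite{BCF} and to Milman and Rotem \cite{MR}. Milman and Yehudayoff \cite{MY} proved the affine version conjectured by Lutwak. See also \cite{HS,KPP,BOS} for related inequalities.

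The rotation group is not the only group with a Hadwiger theorem. Alesker \cite{Alesker} classified the continuous, translation invariant valuations on $\C^m$ that are invariant under the unitary group $\Um$, and Bernig and Fu \cite{BF} determined the monotone ones. The basic examples are the mean volumes of the projections onto the subspaces in one orbit of $\Um$. For $2\le k\le n-2$, where $n=2m$, there is a continuum of orbits, indexed by K\"ahler angles \cite{Tasaki}. Complex and Lagrangian subspaces are special cases.

The usual approaches to (\ref{eq:classical}) are not available for these valuations. Each orbit is a null set in the Grassmannian. Steiner symmetrization uses reflections in hyperplanes, which do not preserve the orbits. Even the Brunn--Minkowski inequality can fail: for complex lines and circled bodies, the mean projection area is a multiple of the squared $L^2$ norm of the support function. Abardia and Wannerer \cite{AW} established Aleksandrov--Fenchel inequalities for $k=2$ and $k=3$ in a range of K\"ahler angles, and they obtained isoperimetric inequalities in these degrees. To our knowledge, theirs is the closest earlier work, and the problem was open for general orbits.

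Our first result solves it for every orbit in every dimension. It also covers the two exceptional groups whose valuations were classified by Bernig \cite{Bernig}. Let $m\ge2$ and $1\le k\le n-1$. Integration over a compact group is with respect to the Haar probability measure.

\begin{Theorem}\label{thm:orbit}
Let $G$ be $\Um$ acting on $\R^{2m}$, or $\Gt$ acting on $\R^7$, or $\Spin(7)$ acting on $\R^8$. If $E$ is a $k$-dimensional real subspace, then
$$\int_G V_k(\proj_{\vartheta E}K)\d\vartheta\ \ge\ \kappa_k\, r(K)^k$$
for every $K\in\Kn$. If $K$ has interior points, then equality holds if and only if $K$ is a ball.
\end{Theorem}

Recall that $\oZ:\Kn\to\R$ is a \emph{valuation} if $\oZ(K\cup L)+\oZ(K\cap L)=\oZ(K)+\oZ(L)$ whenever $K\cup L$ is convex. It is \emph{increasing} if $K\subseteq L$ implies $\oZ(K)\le\oZ(L)$. We call a valuation on convex bodies in $\C^m$ \emph{unitary of degree $k$} if it is continuous, homogeneous of degree $k$, and invariant under translations and under $\Um$. Up to the middle degree, monotonicity alone forces the isoperimetric inequality.

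\begin{Theorem}\label{thm:monotone}
If $\,\oZ\not\equiv0$ is an increasing unitary valuation of degree $k\le m$ on $\C^m$, then
$$\oZ(K)\ge \oZ(\Ball)\,r(K)^k$$
for every convex body $K$. If $K$ has interior points, then equality holds if and only if $K$ is a ball.
\end{Theorem}

\noindent
For $k>m$, we obtain the same conclusion under one additional linear condition on $\oZ$ (see Theorem \ref{thm:main}). It is satisfied by all valuations in Theorem \ref{thm:orbit} for $G=\Um$, and it is automatic in $\C^2$. We do not know whether it can be dropped; the first case not completely covered is $k=4$ in $\C^3$. We also do not treat the quaternionic groups or $\Spin(9)$.

These results carry over to convex functions. As in \cite{CLM}, let $D^{k-1}(\R)$ be the set of continuous, decreasing $\zeta:\R\to[0,\infty)$ with $\int_0^\infty s^{k-1}\zeta(s)\d s<\infty$.

\begin{Theorem}\label{thm:functions}
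Let $\,\oZ$ be a valuation of degree $k$ from Theorem \ref{thm:orbit} or Theorem \ref{thm:monotone}. If $f=\zeta\circ u$ with $u\in\CV$ and $\zeta\in D^{k-1}(\R)$, then
$$\int_0^\infty \oZ(\{f\ge t\})\d t\ \ge\ \oZ(\Ball)\,\kappa_n^{-k/n}\,\|f\|_{n/k}.$$
If $\|f\|_{n/k}>0$, then equality holds if and only if $f$ is a multiple of the characteristic function of a ball.
\end{Theorem}

\noindent
In the setting of Theorem \ref{thm:orbit}, the left side is the mean of (\ref{eq:projf}) over an orbit. Theorem \ref{thm:functions} also bounds the mean width of unitarily equivariant Minkowski valuations on $\CV$ that are built from level sets (see Section \ref{sec:functions}).

The proofs follow a valuation along the Gauss curvature flow. The idea of deriving isoperimetric inequalities from contracting flows is not ours; see Andrews \cite{Andrews}, Topping \cite{Topping} and Schulze \cite{Schulze}, and compare Almgren's use of the Gauss map \cite{Almgren}. We estimate both the valuation and its rate of decrease by the inequality between arithmetic and geometric means. The two estimates combine only if their weights match. For $\Gt$ and $\Spin(7)$, symmetry makes them match. For $\Um$ it does not, and two further steps are needed. First, most of the basic valuations of \cite{BF} have two different integral representations, which gives a free weight. Second, to deal with those that have only one, we follow the minimum over a polytope of valuations instead of a single valuation.

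\section{Preliminaries}

We fix notation and state the results that are quoted later. The standard reference for convex bodies is Schneider's book \cite{Schneider}. Throughout, $1\le k\le n-1$ and
$$d=n-k.$$
We write $\sigma$ for the uniform probability measure on $\sn$ and $P_L$ for the orthogonal projection onto a subspace $L$, viewed as a linear map. For a symmetric map $N$, its compression to $L$ is denoted by $N|_L$. Determinants on the zero space are $1$.

\subsection{Convex Bodies}

For $K\in\Kn$ with support function $h_K$, let $R(v)=R_K(v)$ be the Hessian of $h_K$ at $v\in\sn$, restricted to $v^\perp$. Let $\Kp$ be the set of bodies for which $h_K$ is smooth on $\sn$ and $R$ is positive definite. This set is dense in $\Kn$. Every positive definite map on $v^\perp$ equals $R_K(v)$ for some ellipsoid $K$.

The support function of $\proj_EK$ is the restriction of $h_K$ to $E$. Hence, if $K_t$ is a smooth family in $\Kp$ with $\dot h=\partial_t h_{K_t}$, then
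\begin{equation}\label{eq:varproj}
\frac{\d}{\d t}V_k(\proj_EK_t)=\int_{\sn\cap E}\dot h(w)\det\big(R(w)|_{E\cap w^\perp}\big)\d\cH^{k-1}(w).
\end{equation}
If $z\in E^\perp$ is a unit vector and $W=E+\R z$, then Cauchy's projection formula for $\proj_WK$ reads
\begin{equation}\label{eq:cauchy}
V_k(\proj_EK)=\frac12\int_{\sn\cap W}|z\cdot w|\det\big(R(w)|_{W\cap w^\perp}\big)\d\cH^{k}(w).
\end{equation}

\begin{theorem}[Tso \cite{Tso}]\label{thm:tso}
For every $K\in\Kp$, there is a smooth family $K_t\in\Kp$, $0\le t<T$, such that $K_0=K$ and $\dot h=-1/\det R$, and $K_t$ shrinks to a point as $t\to T$.
\end{theorem}

\noindent
This is the \emph{Gauss curvature flow}. By (\ref{eq:varproj}) with $E=\R^n$,
\begin{equation}\label{eq:volflow}
r(K_t)^n=r(K)^n-nt\qquad\text{and}\qquad nT=r(K)^n .
\end{equation}

For the equality cases of the two exceptional groups, we use affine surface area, normalized so that $\Omega(K)=\int_{\sn}(\det R)^{n/(n+1)}\d\sigma$ on $\Kp$.

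\begin{theorem}[Lutwak \cite{Lutwak}, Hug \cite{Hug}]\label{thm:asa}
The functional $\Omega$ extends to an upper semicontinuous functional on convex bodies with interior points. If $r(K)=1$, then $\Omega(K)\le1$, with equality only for ellipsoids.
\end{theorem}

\subsection{Unitary Valuations}

Let $n=2m$ and let $J$ be multiplication by $i$ on $\C^m$. For $v\in\sn$, put $\xi=Jv$ and $H=\{v,\xi\}^\perp$. Thus $v^\perp=\R\xi\oplus H$, and $H$ is a complex subspace. To a positive definite map $R$ on $v^\perp$ we associate
$$\rho=R\xi\cdot\xi,\qquad M=R|_H-\frac1\rho\,(P_HR\xi)\otimes(P_HR\xi),\qquad \eta=(\det M)^{1/(n-2)}.$$
The map $M$ is a Schur complement, so
\begin{equation}\label{eq:schur}
R|_H\ge M>0\qquad\text{and}\qquad \det R=\rho\,\eta^{n-2}.
\end{equation}

Orient $H$ so that $\Pf J=1$. For a symmetric map $N$ on $H$ and integers $j,q\ge0$ with $j+q\le m-1$, consider the coefficient of $s^jt^q$ in
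\begin{equation}\label{eq:pf}
\Pf\big(J+s\,(JN+NJ)+t\,NJN\big).
\end{equation}
It is positive for the identity $N=I$, since then (\ref{eq:pf}) equals $(1+2s+t)^{m-1}$. Let $p_{j,q}(N)$ be this coefficient, normalized so that $p_{j,q}(I)=1$. It is a unitarily invariant polynomial of degree $j+2q$. Set
$$\gamma_{j,q}(R)=p_{j,q}(R|_H)\qquad\text{and}\qquad \beta_{j,q}(R)=\rho\, p_{j-1,q}(M).$$
For fixed $k$, let $Q$ be the set of integers $q$ with $\max\{0,k-m\}\le q\le k/2$, and write
$$j_q=k-2q,\qquad a_q=m-k+q .$$
Since $j_q+2a_q=d$, the numbers $j_q$ and $a_q$ do not both vanish.

\begin{theorem}[Alesker \cite{Alesker}, Bernig and Fu \cite{BF}]\label{thm:bf}
The space of unitary valuations of degree $k$ has a basis $\nu_q$, $q\in Q$, with the following properties, where $j=j_q$ and $a=a_q$. For $K\in\Kp$,
\begin{equation}\label{eq:tworep}
\nu_q(K)=\int_{\sn}\beta_{j,q}(R)\d\sigma\quad\text{if }j\ge1,\qquad
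\nu_q(K)=\int_{\sn}\gamma_{j,q}(R)\d\sigma\quad\text{if }a\ge1 .
\end{equation}
For a smooth family $K_t$ in $\Kp$,
\begin{equation}\label{eq:firstvar}
\frac{\d}{\d t}\nu_q(K_t)=\int_{\sn}\dot h\,\Big(j^2\gamma_{j-1,q}-j(j-1)\beta_{j-1,q}-4aq\,\gamma_{j+1,q-1}+(4a+2)q\,\beta_{j+1,q-1}\Big)\d\sigma,
\end{equation}
where terms with coefficient zero are omitted.
\end{theorem}

We indicate how to pass from the notation of \cite{BF} to ours. The valuation $\nu_q$ is the Hermitian intrinsic volume $\mu_{k,q}$ divided by $\mu_{k,q}(\Ball)$. Under $v\mapsto(\nabla h_K(v),v)$, the invariant forms of \cite{BF} pull back to $\gamma(w)=\xi\cdot w$, $\beta(w)=\xi\cdot Rw$ and
$$\theta_0(w,w')=Jw\cdot w',\quad \theta_1(w,w')=Jw\cdot Rw'+JRw\cdot w',\quad \theta_2(w,w')=JRw\cdot Rw'.$$
The form $\theta_0+s\theta_1+t\theta_2$ is represented by the matrix in (\ref{eq:pf}), with $N=R|_H$ on $\ker\gamma=H$ and with $N=M$ on $\ker\beta$. Here $\ker\beta$ is identified with $H$ by $P_H$. Consequently, the forms
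$$\beta\wedge\theta_0^a\wedge\theta_1^{j-1}\wedge\theta_2^q\qquad\text{and}\qquad \tfrac12\,\gamma\wedge\theta_0^{a-1}\wedge\theta_1^{j}\wedge\theta_2^q$$
pull back to $C2^j\beta_{j,q}\d\sigma$ and $C2^j\gamma_{j,q}\d\sigma$, with a constant $C$ that depends only on $m$. These forms equal $c_{m,k,q}^{-1}B_{k,q}$ and $c_{m,k,q}^{-1}\Gamma_{k,q}$ in \cite{BF}, and $B_{k,q}$ and $\Gamma_{k,q}$ both integrate to $\mu_{k,q}$. This gives (\ref{eq:tworep}). The formula for $\delta\mu_{k,q}$ in \cite[Section 4]{BF} becomes (\ref{eq:firstvar}).

Let $\oZ=\sum_{q\in Q}c_q\nu_q$ and put $c_q=0$ for $q\notin Q$. By (\ref{eq:firstvar}), the derivative of $\oZ(K_t)$ is the integral of $\dot h$ against the density
\begin{equation}\label{eq:density}
\sum_q A_q\,\gamma_{j_q-1,q}(R)+\sum_q B_q\,\beta_{j_q-1,q}(R),
\end{equation}
where
\begin{align*}
A_q&=j_q^2\,c_q-4(a_q+1)(q+1)\,c_{q+1} &&\text{for } q\ge0,\ a_q\ge0,\ j_q\ge1,\\
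B_q&=(4a_q+6)(q+1)\,c_{q+1}-j_q(j_q-1)\,c_q &&\text{for } q\ge0,\ a_q\ge-1,\ j_q\ge2 .
\end{align*}
Evaluating at balls gives
\begin{equation}\label{eq:sum}
\sum\nolimits_q c_q=\oZ(\Ball)\qquad\text{and}\qquad \sum\nolimits_qA_q+\sum\nolimits_qB_q=k\oZ(\Ball).
\end{equation}
The next lemma is one half of the description of the monotone cone in \cite{BF}. We include its short proof.

\begin{lemma}\label{le:monotone}
If $\,\oZ$ is increasing, then all $A_q$ and $B_q$ are non-negative.
\end{lemma}

\begin{proof}
Since $\dot h$ can be any non-negative smooth function, (\ref{eq:density}) is non-negative for all positive definite $R$. Take $R=\rho\,\xi\otimes\xi+N$ with $N$ a map on $H$. By continuity, we may allow $\rho\ge0$ and $N\ge0$. If $N$ is the projection onto a coordinate subspace $\C^q\oplus\R^l$ of $H$, then (\ref{eq:pf}) equals $(1+2s+t)^q(1+s)^l$. Among the polynomials $p_{j',q'}$ of degree at least $l+2q$, only $p_{l,q}$ is then non-zero at $N$, and it is positive. Choosing $\rho=0$ and $l=j_q-1$ gives $A_q\ge0$. Choosing $\rho=1$ and $l=j_q-2$ gives $B_q\ge0$.
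\end{proof}

\section{Pointwise Inequalities}

We need two applications of the inequality between arithmetic and geometric means. The first is well known. For numbers $\lambda_i$ and a set of indices $S$, write $\lambda_S=\prod_{i\in S}\lambda_i$.

\begin{lemma}\label{le:det}
If $N$ is positive definite and $L$ is a subspace, then $\det(N|_L)\ge\exp\tr(P_L\log N)$. If equality holds, then $NL=L$.
\end{lemma}

\begin{proof}
Let $e_i$ be an orthonormal eigenbasis of $N$ with eigenvalues $\lambda_i$. By the Cauchy--Binet formula, $\det(N|_L)=\sum_Sw_S\lambda_S$, where the $w_S$ are the squared Pl\"ucker coordinates of $L$. They satisfy $\sum_S w_S=1$ and $\sum_{S\ni i}w_S=P_Le_i\cdot e_i$, and the inequality follows. In the case of equality, all $\lambda_S$ with $w_S>0$ coincide. Then the Pl\"ucker vector of $L$ is an eigenvector of the exterior power of $N$, so $NL=L$.
\end{proof}

\begin{lemma}\label{le:pf}
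If $R$ is positive definite, then
$$\gamma_{j,q}(R)\ge\eta^{\,j+2q}\qquad\text{and}\qquad \beta_{j,q}(R)\ge\rho\,\eta^{\,j+2q-1}.$$
\end{lemma}

\begin{proof}
By (\ref{eq:schur}), it suffices to show that
\begin{equation}\label{eq:pineq}
p_{j,q}(N)\ge(\det N)^{l/(n-2)}
\end{equation}
for positive definite $N$ on $H$, where $l=j+2q$. In an orthonormal eigenbasis of $N$, the matrix in (\ref{eq:pf}) has the entries $J_{ii'}\big(1+s(\lambda_i+\lambda_{i'})+t\lambda_i\lambda_{i'}\big)$. Expanding the Pfaffian over perfect matchings shows that
$$p_{j,q}(N)=\sum\nolimits_{|S|=l}w_S\lambda_S .$$
Up to a positive factor, $w_S$ is the contribution to $\Pf J$ of the matchings in which exactly $j$ pairs join $S$ to its complement.

We claim that $w_S\ge0$. Write $J=J_0+J_1$, where $J_0$ is the block diagonal part and $J_1$ the off-diagonal part with respect to $S$ and its complement. Then $w_S$ is a positive multiple of the coefficient of $z^j$ in $\psi(z)=\Pf(J_0+zJ_1)$. The off-diagonal part of $J^2=-I$ gives $J_0J_1+J_1J_0=0$, and therefore
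$$(J_0+zJ_1)^2=J_0^2+z^2J_1^2 .$$
Suppose that $\psi(z)=0$ for some $z\in\C$. Then this matrix annihilates a complex vector $x\neq0$. As $J_0$ and $J_1$ are real and skew-symmetric, we get $|J_0x|^2+z^2|J_1x|^2=0$. Since $Jx\ne0$, it follows that $z^2\le0$. Thus the real polynomial $\psi$ is a constant times a product of factors $z$ and $z^2+b$ with $b>0$. The constant is positive because $\psi(1)=1$. This proves the claim.

The gradient of $p_{j,q}$ at $I$ is symmetric and commutes with the unitary group of $H$, so it is a multiple of $I$. Its trace is $l$ by homogeneity. Hence $\sum_{S\ni i}w_S=l/(n-2)$ for every $i$. Since $\sum_Sw_S=1$, the inequality between arithmetic and geometric means gives (\ref{eq:pineq}).
\end{proof}

\section{Valuations along the Gauss Curvature Flow}

In this section, we reduce isoperimetric inequalities to a pair of estimates on smooth bodies. We consider continuous functionals $\oZ:\Kn\to\R$ that are homogeneous of degree $k$ and continuously differentiable along smooth families in $\Kp$. For $K\in\Kp$ with Gauss curvature flow $K_t$, put
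$$\oZ^\flat(K)=-\frac1k\,\frac{\d}{\d t}\Big|_{t=0}\oZ(K_t).$$
Let $\cZ$ be a finite set of such functionals and let $\Zm(K)=\min_{\oZ\in\cZ}\oZ(K)$. We call $\cZ$ \emph{balanced} if the following holds. Whenever $K\in\Kp$ and $\oZ\in\cZ$ satisfy $\oZ(K)=\Zm(K)$, there is a positive continuous function $X$ on $\sn$ with
\begin{equation}\label{eq:balanced}
\oZ(K)\ge\int_{\sn}X\d\sigma\qquad\text{and}\qquad \oZ^\flat(K)\ge\int_{\sn}X^{-d/k}\d\sigma .
\end{equation}

\begin{lemma}\label{le:flow}
If $\cZ$ is balanced, then $\Zm(K)\ge r(K)^k$ for every $K\in\Kn$.
\end{lemma}

\begin{proof}
By continuity, we may assume that $K\in\Kp$. The function $t\mapsto\Zm(K_t)$ is positive and locally Lipschitz on $[0,T)$. Where it is differentiable, its derivative is that of any $\oZ\in\cZ$ attaining the minimum. For such $t$ and $\oZ$, (\ref{eq:balanced}) and Jensen's inequality give $\oZ^\flat(K_t)\ge\oZ(K_t)^{-d/k}$. Thus $D(t)=\Zm(K_t)^{n/k}-r(K_t)^n$ satisfies, by (\ref{eq:volflow}),
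\begin{equation}\label{eq:D}
-D'(t)=n\big(\oZ(K_t)^{d/k}\,\oZ^\flat(K_t)-1\big)\ge0
\end{equation}
for almost every $t$. Since $\liminf_{t\to T}D(t)\ge0$, we obtain $D(0)\ge0$.
\end{proof}

The next lemma prepares the discussion of equality. No regularity of the extremal body is needed.

\begin{lemma}\label{le:almost}
Let $\cZ$ be balanced and let $K\in\Kn$ satisfy $\Zm(K)=r(K)=1$. Then there are $\oZ\in\cZ$ and bodies $L_i\in\Kp$ converging to $K$ such that $\oZ(L_i)=\Zm(L_i)$ and $\oZ^\flat(L_i)\to1$. If $X_i$ satisfies {\rm(\ref{eq:balanced})} for $L_i$, then, along a subsequence, $X_i\to1$ almost everywhere and $\int_{\sn} X_i^{-d/k}\d\sigma\to1$.
\end{lemma}

\begin{proof}
Choose $K^i\in\Kp$ converging to $K$, and let $D_i$ be the function $D$ associated with $K^i$. Then $D_i\ge0$ by Lemma \ref{le:flow}, and $D_i(0)\to0$. Put $\delta_i=\sqrt{D_i(0)}+1/i$. For large $i$, the flow exists on $[0,\delta_i]$ by (\ref{eq:volflow}), and $\int_0^{\delta_i}(-D_i')\d t\le\delta_i^2$. So there is $t_i\in(0,\delta_i)$ at which (\ref{eq:D}) holds and $-D_i'(t_i)\le\delta_i$.

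Let $L_i=K^i_{t_i}$. Since $L_i\subseteq K^i$ and $r(L_i)\to1$, every accumulation point of $(L_i)$ is a subset of $K$ with the same volume. Hence $L_i\to K$. After passing to a subsequence, a single $\oZ\in\cZ$ attains the minimum at all $L_i$. Then $\oZ(L_i)\to1$, and (\ref{eq:D}) gives $\oZ^\flat(L_i)\to1$.

The function $\phi(x)=kx^{-d/k}+dx-n$ is non-negative on $(0,\infty)$, vanishes only at $x=1$, and tends to infinity at both ends. By (\ref{eq:balanced}), we have $\int\phi(X_i)\d\sigma\to0$. Thus $X_i\to1$ almost everywhere along a subsequence. The last assertion follows from Fatou's lemma and (\ref{eq:balanced}).
\end{proof}

\section{Monotone Unitary Valuations}

We now prove the general result on unitary valuations. For $\oZ=\sum_qc_q\nu_q$, set
$$\tau(\oZ)=\frac1d\sum\nolimits_qA_q .$$
Let $\cC$ be the set of unitary valuations of degree $k$ such that
$$\oZ(\Ball)=1,\qquad \tau(\oZ)\le1,\qquad\text{and all $A_q$ and $B_q$ are non-negative.}$$
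By Lemma \ref{le:monotone}, it contains every increasing $\oZ$ with $\oZ(\Ball)=1$ and $\tau(\oZ)\le1$.

\begin{theorem}\label{thm:main}
If $\,\oZ\in\cC$, then $\oZ(K)\ge r(K)^k$ for every $K\in\Kn$. If $K$ has interior points, then equality holds if and only if $K$ is a ball.
\end{theorem}

If $q$ and $q+1$ belong to $Q$, then the conditions $B_q\ge0$ and $A_q\ge0$ read
\begin{equation}\label{eq:ratios}
\frac{j_q(j_q-1)}{(4a_q+6)(q+1)}\,c_q\ \le\ c_{q+1}\ \le\ \frac{j_q^2}{4(a_q+1)(q+1)}\,c_q .
\end{equation}
The factor on the left is positive and smaller than the one on the right. Since $\sum_qc_q=1$, it follows for $\oZ\in\cC$ that $c_q>0$ for all $q\in Q$, and that $A_q$ and $B_q$ in (\ref{eq:ratios}) do not both vanish. In particular, $\cC$ is a polytope. Let $\cZ$ be the set of its vertices. Then $\Zm(K)$ is the minimum of $\oZ(K)$ over all of $\cC$. We say that $\oZ\in\cC$ is \emph{minimal at $K$} if $\oZ(K)=\Zm(K)$.

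For $d=1$, the set $Q$ has one element, and $\cC$ consists of one valuation, which has $\tau=1$. Hence $\tau(\oZ)<1$ implies $d\ge2$.

\subsection{The Inequality}

By (\ref{eq:tworep}), each $\nu_q$ has two integral representations, except when $q=k-m$ or $q=k/2$. Minimality gives information on these two valuations.

\begin{lemma}\label{le:ends}
Let $\,\oZ\in\cC$ be minimal at $K\in\Kn$. Then $\nu_q(K)\ge\oZ(K)$ in each of the following cases:
\begin{itemize}
\item[(i)] $k\ge m$, $q=k-m$, $\tau(\oZ)<1$ and $B_q>0$;
\item[(ii)] $k$ is even, $q=k/2$ and $A_{q-1}>0$.
\end{itemize}
\end{lemma}

\begin{proof}
Consider the coefficients in (\ref{eq:density}) for $\nu_q$ itself. In case (i), the only negative one is $B_q$. In case (ii), the only negative one is $A_{q-1}$, and $\tau(\nu_q)\le0$. In both cases, $(1-\varepsilon)\oZ+\varepsilon\nu_q\in\cC$ for small $\varepsilon>0$. The claim follows from minimality.
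\end{proof}

For $K\in\Kp$, the quantities $\rho$ and $\eta$ are positive continuous functions on $\sn$. Put
$$I_\beta=\int_{\sn}\rho\,\eta^{k-1}\d\sigma\qquad\text{and}\qquad I_\gamma=\int_{\sn}\eta^k\d\sigma .$$
By (\ref{eq:tworep}) and Lemma \ref{le:pf},
\begin{equation}\label{eq:lower}
\nu_q(K)\ge I_\beta\quad\text{for }q\ne k/2,\qquad\qquad \nu_q(K)\ge I_\gamma\quad\text{for }q\ne k-m .
\end{equation}
The following lemma is the main step of the proof.

\begin{lemma}\label{le:key}
If $\,\oZ\in\cC$ is minimal at $K\in\Kp$ and $\tau=\tau(\oZ)$, then
$$\oZ(K)\ge\tau I_\beta+(1-\tau)I_\gamma .$$
\end{lemma}

\begin{proof}
First, suppose that $I_\beta\ge I_\gamma$. By (\ref{eq:lower}), we have $\oZ(K)\ge I_\gamma$, which settles the case $\tau=0$. For $\tau>0$, we show that $\oZ(K)\ge I_\beta$. If $k$ is odd, this follows from (\ref{eq:lower}).

Let $k$ be even. Define $\oZ^*=\sum_qc_q^*\nu_q$ by $\oZ^*(\Ball)=1$ and by equality on the right side of (\ref{eq:ratios}) for all $q$. All its coefficients $A_q$ vanish, so $\oZ^*\in\cC$ and $\tau(\oZ^*)=0$. In particular, $\oZ\neq\oZ^*$. By (\ref{eq:ratios}), the ratio $c_q/c_q^*$ is non-increasing in $q$. Thus, with $\lambda=c_{k/2}/c^*_{k/2}$, the numbers $c_q-\lambda c_q^*$ are non-negative and the one with $q=k/2$ vanishes. Their sum is $1-\lambda$, which is positive since $\oZ\ne\oZ^*$. Using (\ref{eq:lower}) and then minimality, we get
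$$\oZ(K)\ge\lambda\oZ^*(K)+(1-\lambda)I_\beta\ge\lambda\oZ(K)+(1-\lambda)I_\beta .$$
Hence $\oZ(K)\ge I_\beta$.

Second, suppose that $I_\gamma>I_\beta$. If $k<m$, then (\ref{eq:lower}) gives $\oZ(K)\ge I_\gamma$. Let $k\ge m$ and $q=k-m$, so that $j_q=d$ and $a_q=0$. By (\ref{eq:lower}),
$$\oZ(K)\ge c_q\,\nu_q(K)+(1-c_q)I_\gamma\ge c_qI_\beta+(1-c_q)I_\gamma .$$
This proves the lemma if $c_q\le\tau$.

It remains to consider $c_q>\tau$. Then $\tau<1$, so $d\ge2$ and $c_q<1$. If $B_q$ were zero, we would have
$$d\,\tau\ge A_q=\Big(d^2-\frac23\,d(d-1)\Big)c_q=\frac{d(d+2)}3\,c_q\ge d\,c_q,$$
a contradiction. Thus $B_q>0$, and Lemma \ref{le:ends} gives $\nu_q(K)\ge\oZ(K)$. Therefore $\oZ(K)\ge c_q\oZ(K)+(1-c_q)I_\gamma$, that is, $\oZ(K)\ge I_\gamma$.
\end{proof}

For $\oZ\in\cC$ with $\tau=\tau(\oZ)$, define
$$\theta=\frac{d\,\tau}k,\qquad X=\rho^{\tau}\eta^{k-\tau},\qquad w(z)=\theta z^{1-\theta}+(1-\theta)z^{-\theta}\quad(z>0).$$
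By (\ref{eq:sum}), we have $\sum_qA_q=k\theta$ and $\sum_qB_q=k(1-\theta)$. Hence $0\le\theta\le1$ and $w\ge1$. Since $0\le\tau\le1$, the inequality between arithmetic and geometric means also gives
\begin{equation}\label{eq:X}
\tau I_\beta+(1-\tau)I_\gamma\ge\int_{\sn}X\d\sigma .
\end{equation}

\begin{lemma}\label{le:speed}
For $\oZ\in\cC$ and $K\in\Kp$,
$$\oZ^\flat(K)\ge\int_{\sn}X^{-d/k}\,w(\eta/\rho)\d\sigma .$$
\end{lemma}

\begin{proof}
By Lemma \ref{le:pf}, the density (\ref{eq:density}) is at least $k\big(\theta\eta^{k-1}+(1-\theta)\rho\,\eta^{k-2}\big)$. Along the flow, $\dot h=-1/(\rho\,\eta^{n-2})$. Hence
$$\oZ^\flat(K)\ge\int_{\sn}\eta^{-d}\big(\theta\,\eta/\rho+1-\theta\big)\d\sigma .$$
Since $X^{-d/k}=\eta^{-d}(\eta/\rho)^\theta$, this is the assertion.
\end{proof}

Lemma \ref{le:key}, (\ref{eq:X}) and Lemma \ref{le:speed} show that $\cZ$ is balanced. The inequality in Theorem~\ref{thm:main} now follows from Lemma \ref{le:flow}.

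\subsection{The Case of Equality}

Balls give equality. Conversely, suppose that equality holds for some valuation in $\cC$ and some $K$ with $r(K)=1$. Then $\Zm(K)=1$. Take $\oZ\in\cZ$ and $L_i\to K$ from Lemma~\ref{le:almost}, and let $\rho_i$, $\eta_i$ and $X_i$ be the functions associated with $L_i$. We may assume that $X_i\to1$ almost everywhere. By continuity, $\oZ(K)=1$, so $\oZ$ is minimal at $K$. We claim that
\begin{equation}\label{eq:allq}
\nu_q(K)\ge1\qquad\text{for every }q\in Q.
\end{equation}

Suppose that $0<\theta<1$. By Lemmas \ref{le:almost} and \ref{le:speed},
$$\int_{\sn}X_i^{-d/k}\big(w(\eta_i/\rho_i)-1\big)\d\sigma\to0 .$$
The function $w-1$ vanishes only at $1$ and tends to infinity at $0$ and at $\infty$. Hence, along a subsequence, $\eta_i/\rho_i\to1$ almost everywhere. Together with $X_i\to1$, this gives $\rho_i\to1$ and $\eta_i\to1$ almost everywhere. Now (\ref{eq:allq}) follows from (\ref{eq:lower}) and Fatou's lemma.

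Suppose next that $\theta\in\{0,1\}$. By (\ref{eq:lower}) and (\ref{eq:X}), we have $\nu_q(L_i)\ge\int X_i\d\sigma$ for every $q$ other than $k-m$ and $k/2$. This also holds for $q=k/2$ if $\tau=0$, and for $q=k-m$ if $\tau=1$. For all these $q$, Fatou's lemma gives $\nu_q(K)\ge1$.

If $\theta=0$, then $\tau=0$, and only $q=k-m$ with $k\ge m$ is left. Here $A_q=0$, so $B_q>0$, and Lemma \ref{le:ends}(i) applies. If $\theta=1$, then $k/d=\tau\le1$. Thus $k\le m$, and $\tau=1$ if $k=m$. So only $q=k/2$ is left. Here $B_{q-1}=0$, so $A_{q-1}>0$, and Lemma \ref{le:ends}(ii) applies. This proves (\ref{eq:allq}).

Since $\sum_qc_q\nu_q(K)=1=\sum_qc_q$ and all $c_q$ are positive, $\nu_q(K)=1$ for every $q\in Q$. Thus every unitary valuation of degree $k$ takes the same value at $K$ and at $\Ball$. In particular, $V_k(K)=V_k(\Ball)$, and $K$ is a ball by the equality case of (\ref{eq:classical}). This completes the proof of Theorem \ref{thm:main}.

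\subsection{Proof of Theorem \ref{thm:monotone}}

Since $\oZ$ is increasing, vanishes on points and is not identically zero, $\oZ(\Ball)>0$. So we may assume that $\oZ(\Ball)=1$. By Lemma \ref{le:monotone} and (\ref{eq:sum}), we have $\tau(\oZ)\le k/d$, and $k/d\le1$ because $k\le m$. Hence $\oZ\in\cC$, and Theorem \ref{thm:main} applies.

\section{Mean Projection Volumes}

This section contains the proof of Theorem \ref{thm:orbit}. Let $G$ be one of the groups listed there and put
$$\oZ_E(K)=\frac1{\kappa_k}\int_GV_k(\proj_{\vartheta E}K)\d\vartheta .$$
This is a continuous, increasing valuation of degree $k$ that is invariant under translations and under $G$, and $\oZ_E(\Ball)=1$.

Let $\pi$ be the joint distribution of $v=\vartheta w$ and $L=\vartheta(E\cap w^\perp)$, where $\vartheta\in G$ and $w\in\sn\cap E$ are independent and uniformly distributed. By (\ref{eq:varproj}),
\begin{equation}\label{eq:varorbit}
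\frac{\d}{\d t}\oZ_E(K_t)=k\int\dot h(v)\det\big(R(v)|_L\big)\d\pi(v,L).
\end{equation}
The measure $\pi$ is $G$ invariant and $G$ is transitive on $\sn$. Hence $v$ has distribution $\sigma$, and the conditional distributions $\pi_v$ of $L$ can be chosen so that $\pi_{\vartheta v}$ is the image of $\pi_v$ under $\vartheta$.

\begin{lemma}\label{le:orbit}
If $G=\Um$, then $\oZ_E\in\cC$.
\end{lemma}

\begin{proof}
By Lemma \ref{le:monotone}, it suffices to show that $\tau(\oZ_E)\le1$. In (\ref{eq:varorbit}), the function $\dot h$ is arbitrary. Hence the density (\ref{eq:density}) equals $k\int\det(R|_L)\d\pi_v(L)$ for every $v$ and every positive definite $R$. Choose $R=I+\xi\otimes\xi$. Then all $\gamma_{j,q}$ equal $1$ and all $\beta_{j,q}$ equal $2$, while $\det(R|_L)=1+|P_LJv|^2$. By (\ref{eq:sum}),
$$\sum\nolimits_qB_q=k\int|P_LJv|^2\d\pi_v(L).$$
The right side does not depend on $v$. So it equals $k$ times the mean of $|P_EJw|^2$ over $w\in\sn\cap E$. Therefore, with the Hilbert--Schmidt norm,
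$$\sum\nolimits_qA_q=k-\|P_EJP_E\|^2=\|P_{E^\perp}JP_E\|^2\le\|P_{E^\perp}\|^2=d .$$
Thus $\tau(\oZ_E)\le1$.
\end{proof}

The groups $\Gt$ and $\Spin(7)$ act transitively on orthonormal pairs of vectors, because the stabilizers of a unit vector are $\operatorname{SU}(3)$ acting on $\R^6$ and $\Gt$ acting on $\R^7$ (see \cite{Bernig}).

\begin{lemma}\label{le:pairs}
If $G$ is transitive on orthonormal pairs, then {\rm(\ref{eq:balanced})} holds for $\oZ_E$ and every $K\in\Kp$ with $X=(\det R)^{k/(n-1)}$.
\end{lemma}

\begin{proof}
Let $\varpi$ be a $G$ invariant probability measure on pairs $(v,L)$, where $L$ is an $l$-dimensional subspace of $v^\perp$. The conditional mean of $P_L$ given $v$ commutes with the stabilizer of $v$, so it equals $l/(n-1)$ times the identity of $v^\perp$. By Lemma \ref{le:det} and Jensen's inequality,
\begin{equation}\label{eq:iso}
\int\det\big(R(v)|_L\big)\d\varpi_v(L)\ge(\det R(v))^{l/(n-1)} .
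\end{equation}
Averaging (\ref{eq:cauchy}) over $G$ shows that $\oZ_E(K)=\int\det(R(v)|_L)\d\varpi(v,L)$ for such a measure with $l=k$. This gives the first inequality in (\ref{eq:balanced}). Applying (\ref{eq:iso}) to $\pi$, where $l=k-1$, and using (\ref{eq:varorbit}), we obtain
$$\oZ_E^\flat(K)\ge\int_{\sn}(\det R)^{\frac{k-1}{n-1}-1}\d\sigma=\int_{\sn}X^{-d/k}\d\sigma,$$
which is the second.
\end{proof}

\subsection{Proof of Theorem \ref{thm:orbit}}

For $G=\Um$, the theorem follows from Lemma \ref{le:orbit} and Theorem \ref{thm:main}.

Let $G$ be $\Gt$ or $\Spin(7)$. By Lemma \ref{le:pairs}, the set $\{\oZ_E\}$ is balanced, and Lemma \ref{le:flow} gives the inequality. Suppose that $\oZ_E(K)=r(K)=1$. Lemma \ref{le:almost} provides $L_i\to K$ with $\det R_{L_i}\to1$ almost everywhere. By Fatou's lemma and Theorem \ref{thm:asa}, we have $\Omega(K)\ge1$, so $K$ is an ellipsoid.

Up to a translation, $K=N^{1/2}\Ball$ with $N$ positive definite and $\det N=1$. The mean of $P_{\vartheta E}$ over $G$ is a multiple of the identity. Hence Lemma \ref{le:det} and Jensen's inequality give
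$$1=\oZ_E(K)=\int_G\det(N|_{\vartheta E})^{1/2}\d\vartheta\ge\exp\Big(\frac12\int_G\tr(P_{\vartheta E}\log N)\d\vartheta\Big)=1 .$$
So equality holds in Lemma \ref{le:det} for every $\vartheta$, and all subspaces $\vartheta E$ are invariant under $N$. Given an orthonormal pair $v,w$, there is $\vartheta\in G$ with $v\in\vartheta E$ and $w\perp\vartheta E$. Thus $Nv\cdot w=0$ for all such pairs. It follows that $N=I$, and $K$ is a ball.

\section{Valuations on Convex Functions}\label{sec:functions}

Let $u\in\CV$ and $\zeta\in D^{k-1}(\R)$, and set $f=\zeta\circ u$ with the convention $\zeta(+\infty)=0$. For $0<t\le\max f$, the set $\{f\ge t\}$ is a convex body. Valuations are set equal to zero on the empty set.

There are constants $a>0$ and $b\in\R$ with $u(x)>a|x|+b$ for all $x$ (see \cite[Lemma 1.3]{CLM}). For an increasing valuation $\oZ$ of degree $k$, this gives
\begin{equation}\label{eq:finite}
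\int_0^\infty\oZ(\{f\ge t\})\d t\le\oZ(\Ball)\,\frac k{a^k}\int_b^\infty(s-b)^{k-1}\zeta(s)\d s<\infty .
\end{equation}

\subsection{Proof of Theorem \ref{thm:functions}}

Let $p=n/k$ and $y(t)=V_n(\{f\ge t\})^{1/p}$. By Theorem \ref{thm:orbit} or Theorem \ref{thm:monotone},
\begin{equation}\label{eq:layers}
\int_0^\infty\oZ(\{f\ge t\})\d t\ge\oZ(\Ball)\,\kappa_n^{-k/n}\int_0^\infty y(t)\d t .
\end{equation}
Since $y$ is non-increasing, $t\,y(t)\le\int_0^ty(s)\d s$. Hence
\begin{equation}\label{eq:hardy}
\|f\|_p^p=\int_0^\infty p\,(t\,y(t))^{p-1}y(t)\d t\le\Big(\int_0^\infty y(t)\d t\Big)^p,
\end{equation}
which proves the inequality.

Multiples of characteristic functions of balls give equality. Conversely, suppose that equality holds and $\|f\|_p>0$. Then the domain of $u$ has interior points. Since $\zeta$ is continuous, so does $\{f\ge t\}$ for $0<t<\max f$. Equality in (\ref{eq:hardy}) forces $y$ to be constant on this interval. As the level sets are nested convex bodies, they all coincide with one body $K$. Thus $f$ is a multiple of the characteristic function of $K$, and equality in (\ref{eq:layers}) shows that $K$ is a ball.

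\subsection{Minkowski Valuations}

Let $\Phi:\Kn\to\Kn$ be a continuous, increasing, translation invariant valuation with respect to Minkowski addition. Suppose that it commutes with $\Um$, is homogeneous of degree $k\le m$ and is not identically $\{0\}$. Following the construction in \cite{CLM}, define $\Phi_\zeta(u)$ by
$$h_{\Phi_\zeta(u)}(z)=\int_0^\infty h_{\Phi\{\zeta\circ u\ge t\}}(z)\d t .$$
The integral converges by (\ref{eq:finite}), and $\Phi_\zeta$ is a decreasing, translation invariant Minkowski valuation on $\CV$ that commutes with $\Um$. The map $K\mapsto V_1(\Phi K)$ satisfies the assumptions of Theorem \ref{thm:monotone}. Since $V_1$ is a multiple of the mean of the support function, Theorem \ref{thm:functions} gives
$$V_1\big(\Phi_\zeta(u)\big)\ge V_1(\Phi\Ball)\,\kappa_n^{-k/n}\,\|\zeta\circ u\|_{n/k}$$
for every $u\in\CV$, with the same cases of equality.

\end{document}
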